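\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem*{MainThm}{Main Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Facts}[Thm]{Facts}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\nor}{nor}
\DeclareMathOperator{\val}{val}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\fD}{\mathfrak D}
\newcommand{\pP}{\mathsf P}
\newcommand{\pQ}{\mathsf Q}
\newcommand{\cat}{{}^\frown}

\begin{document}
\title{Creature forcing and large continuum: Two simple P-points}
\author{Claude}
\date{Autonomous unpublished manuscript}

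\begin{abstract}
A simple $P_\kappa$-point is an ultrafilter on $\omega$ generated by a tower of
length $\kappa$. We prove that for every regular $\kappa\geq\aleph_2$ a simple
$P_{\aleph_1}$-point and a simple $P_\kappa$-point can coexist. In particular,
$\mathfrak u=\aleph_1$ is consistent with an arbitrarily large splitting number.
The earlier models have $\kappa=2^{\aleph_0}=\aleph_2$. We use a single creature
forcing with an ordered set of indices, whose bigness comes from idempotent
ultrafilters.
\end{abstract}
\maketitle

\section*{Introduction}

We study the possible characters of simple P-points.

Let $\kappa$ be regular and uncountable. A nonprincipal ultrafilter on $\omega$
is a \emph{simple $P_\kappa$-point} if it is generated, modulo finite sets, by a
$\subseteq^*$-decreasing sequence of length $\kappa$. Recall that $\mathfrak u$
is the least size of a base of a nonprincipal ultrafilter on $\omega$, and that
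$\mathfrak s$ is the least size of a family of sets that together split every
infinite subset of $\omega$. As usual, $\mathfrak b$ and $\mathfrak d$ are the
bounding and the dominating number.

A simple $P_\kappa$-point witnesses $\mathfrak u\leq\kappa\leq\mathfrak s$. So
simple P-points of two different characters can only exist if
$\mathfrak u<\mathfrak s$.

Nyikos~\cite{Ny} showed that the character of a simple P-point is $\mathfrak b$
or $\mathfrak d$, and he raised the question whether two characters can occur
together. Blass and Shelah~\cite{BS87} forced
$\mathfrak u=\aleph_1<\mathfrak s=\aleph_2$. Their argument for simple P-points
of characters $\aleph_1$ and $\aleph_2$ turned out to have a gap. That result was
established by Br\"auninger and Mildenberger~\cite{BM}, using a forcing of
Guzm\'an and Kalajdzievski~\cite{GK}.

All these models are countable support iterations and satisfy
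$2^{\aleph_0}=\aleph_2$. To our knowledge it has remained open whether any other
pair of characters is possible, and even whether $\mathfrak u<\mathfrak s$ is
consistent with $2^{\aleph_0}>\aleph_2$. Finite support iterations give arbitrary
gaps between $\mathfrak u$ and $\mathfrak d$ \cite{BS89} and between
$\mathfrak b$ and $\mathfrak s$ \cite{BF}, but their Cohen reals force
$\mathfrak s\leq\mathrm{non}(\mathcal M)\leq\mathrm{cov}(\mathcal M)\leq\mathfrak u$.

We answer both questions:

\begin{MainThm}
Assume CH. Let $\kappa\geq\aleph_2$ be regular and let
$\mu=\mu^{\aleph_0}\geq\kappa$. Then there is a proper, $\aleph_2$-cc forcing
notion $Q$ which preserves all P-points and forces that there are a simple
$P_{\aleph_1}$-point and a simple $P_\kappa$-point, and that
\[
  \mathfrak u=\aleph_1,\qquad \mathfrak s=\mathfrak d=\kappa,\qquad
  2^{\aleph_0}=\mu.
\]
\end{MainThm}
(The smaller ultrafilter comes from the ground model. Our method says nothing
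about pairs of characters that are both above $\aleph_1$.)

The forcing is modelled on the construction of Kellner and Shelah~\cite{KS}.
They replace a long iteration by one creature forcing whose conditions are
countable ground model objects. Each creature serves finitely many indices at
once, the indices have restricted memory, and isomorphic conditions can be
amalgamated level by level at some cost in norm. This gives the $\aleph_2$-cc for
any number of indices. That construction and its descendants \cite{FGKS,CKM} are
$\omega^\omega$-bounding, so they keep $\mathfrak s=\aleph_1$. We therefore order
the indices and let final segments of them pause for arbitrarily long. Creatures
then have to be glued, and we do not use halving.

Other ingredients have predecessors too. Norms defined by colorings, and the
parity argument in Lemma~\ref{lem:ppoint}, go back to~\cite{BS87}. Idempotent
ultrafilters that absorb each other are used by Gowers~\cite{Go} and
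Lupini~\cite{Lu}. The induction in Section~\ref{ss:proper} imitates Shelah's
proof that countable support iterations preserve properness~\cite{Sh}. The main
new step is Lemma~\ref{lem:big}, which produces idempotents that respect the
norm.

In the first of the two parts of the paper we define the forcing and prove
properness and the chain condition. In the second part we show that old P-points
survive and that the generic tower generates an ultrafilter.

\section{The ordered creature forcing}

Throughout this part, $\lambda>0$ is a fixed ordinal, the set of indices.

\subsection{Creatures, states and conditions}

\begin{Def}
\begin{itemize}
\item A \emph{creature} is a finite nonempty partial order $T$ whose elements
$\nu$, called \emph{nodes}, carry finite sets
$\emptyset\neq\nu^-\subseteq\nu^+\subseteq\omega$ such that $\nu_0<\nu_1$ implies
$\nu_1^+\subseteq\nu_0^-$.
\item $\nor(T)$ is the largest $n$ for which player II has a winning strategy in
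the following game of $n$ rounds. In each round, I colors $\omega$ with $n$
colors, and II has to play a node $\nu$, strictly above her earlier nodes, such
that $\nu^+$ is monochromatic.
\item A \emph{skeleton} is a sequence $\bT=(T_n)_{n\in\omega}$ of creatures such
that $\nor(T_n)\to\infty$ and all sets of $T_n$ lie below all sets of $T_{n+1}$.
The nodes of $T_n$ have \emph{level} $n$.
\item A \emph{word} is a finite partial function $w$ on $\omega$ with
$w(n)\in T_n$. Its levels are the elements of its domain, and
$w^\pm=\bigcup_n w(n)^\pm$. We regard nodes as words.
\item $v<w$ means that $\dom(w)\subseteq\dom(v)$ and $v(n)<w(n)$ for all
$n\in\dom(w)$; and $v\leq w$ is defined analogously.
\end{itemize}
\end{Def}

So $v<\emptyset$ holds for every $v$, even for $v=\emptyset$. If $v<w$, then
$w^+\subseteq v^-$. For an example of a skeleton, let $T_n$ be a chain of $n+1$
nodes with all sets equal to $\{n\}$.

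\begin{Def}
A \emph{refinement} $R:\bT'\to\bT$ assigns to each node $\nu$ of $\bT'$ a finite
set $R(\nu)$ of nonempty words of $\bT$. We require $R(\nu)\neq\emptyset$ for all
but finitely many $\nu$, and, whenever $v_i\in R(\nu_i)$ for $i=0,1$:
\begin{itemize}
\item $\nu_0^-\subseteq v_0^-$ and $v_0^+\subseteq\nu_0^+$.
\item If $\nu_0<\nu_1$, then $v_0<v_1$.
\item If $\nu_0$ has smaller level than $\nu_1$, then all levels of $v_0$ are
below all levels of $v_1$.
\end{itemize}
For a word $w$, let $R(w)$ be the set of all unions $\bigcup_{n\in\dom(w)}v_n$
with $v_n\in R(w(n))$. In particular $R(\emptyset)=\{\emptyset\}$.
\end{Def}

Refinements preserve $<$ on words. They are closed under the composition
$(R\circ R')(\nu)=\bigcup_{v\in R'(\nu)}R(v)$. We write $R=^*R'$ if $R$ and $R'$
agree on all but finitely many nodes.

\begin{Def}
An \emph{automaton} over $\bT$ is a countable set of \emph{states}. Each state
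$P$ has a countable nonempty $\dom(P)\subseteq\lambda$, whose minimum is the
\emph{leader} of $P$, a finite \emph{value} $\val(P)\subseteq\omega$, and a
\emph{clock} in $\omega$.

A \emph{segment} is a finite sequence of states in which each domain lies
entirely below the next one. Its domain is the union of these domains, and its
leaders are the leaders of its states.

For each state $P$ and each nonempty word $w$ with no level below the clock of
$P$, the automaton specifies a segment $P\cdot w$ of its states such that:
\begin{itemize}
\item[(A1)] $\dom(P\cdot w)=\dom(P)$, and all clocks in $P\cdot w$ exceed all
levels of $w$.
\item[(A2)] The first state of $P\cdot w$ has value $\val(P)\cup b$ for some
$w^-\subseteq b\subseteq w^+$.
\item[(A3)] Each $\xi\in\dom(P)$ is a leader of $P\cdot w$ whenever the least
level of $w$ is large enough (depending on $P$ and $\xi$).
\end{itemize}
\end{Def}

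A state always comes with its automaton, and in general the states of a segment
may come from different automata. Formally, the states of an automaton are
indexed by natural numbers. By $[\xi]$ we denote a state with domain $\{\xi\}$
and empty value, in an automaton where each word $w$ just adds $w^+$ to the value.

\begin{Rem}
A state is a group of indices that still move together. The leaders and their
values correspond to the finite supports and the trunks of~\cite{KS}. The memory
is restricted: a state knows nothing about the other states of a segment.
\end{Rem}

\begin{Def}
An \emph{evolution} $h$ leads from a segment to a segment with the same domain,
called its \emph{end}, and it assigns a word $h_\rho$ to each $\rho$ in this
domain. Evolutions are generated by four rules:
\begin{itemize}
\item[(E1)] Every segment evolves to itself, with all $h_\rho$ empty.
\item[(E2)] $(P)$ evolves to $P\cdot w$, with all $h_\rho=w$.
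\item[(E3)] An evolution $h$ can be followed by an evolution $h'$ of its end. The
words are $h_\rho\cup h'_\rho$.
\item[(E4)] If $\vec S\cat\vec S'$ is a segment, then evolutions $h$ of $\vec S$
and $h'$ of $\vec S'$ can be put side by side, provided that $h_\rho<h'_\sigma$
for all $\rho,\sigma$.
\end{itemize}
\end{Def}

The following facts are proved by a simultaneous induction on the rules. The
first one shows that the unions in (E3) are words.

\begin{Facts}\label{facts:ev}
Let $h$ be an evolution of $\vec S$.
\begin{enumerate}
\item\label{ev:clock} The levels used by $h$ are at least the first clock of
$\vec S$, and less than the first clock of the end.
\item\label{ev:mon} $h$ takes finitely many values. If $\rho<\sigma$, then
$h_\rho\leq h_\sigma$; and $h_\rho<h_\sigma$ if $\rho$ and $\sigma$ belong to
different states of $\vec S$.
\item\label{ev:val} A leader $\rho$ of $\vec S$ remains a leader, and its value
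gains a set between $h_\rho^-$ and $h_\rho^+$.
\end{enumerate}
\end{Facts}

A \emph{late step} of $(P_1,\dots,P_k)$ is the evolution to
$(P_1\cdot\nu_1)\cat\cdots\cat(P_k\cdot\nu_k)$, for a chain $\nu_1<\dots<\nu_k$ of
sufficiently high level. Such chains exist since the norms tend to infinity.

\begin{Def}
Let $R:\bT'\to\bT$ be a refinement. An \emph{$R$-simulation} is a relation $\sim$
between states over $\bT'$ and (possibly empty) segments over $\bT$ such that
$P\sim\vec S$ implies:
\begin{itemize}
\item $\dom(\vec S)\subseteq\dom(P)$. If the first state of $\vec S$ has the same
leader as $P$, then it has the same value.
\item If $P\cdot w=(P_1,\dots,P_k)$, then there is an evolution $h$ of $\vec S$
with all $h_\rho\in R(w)$, whose end has the form
$\vec S_1\cat\cdots\cat\vec S_k$ with $P_i\sim\vec S_i$.
\end{itemize}
The union of all $R$-simulations is an $R$-simulation $\sim_R$. We write
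$(P_1,\dots,P_k)\leq^0_R\vec S$ if $\vec S=\vec S_1\cat\cdots\cat\vec S_k$ with
$P_i\sim_R\vec S_i$. We write $\vec P\leq_R\vec S$ if $\vec P\leq^0_R\vec S'$ for
the end $\vec S'$ of some evolution of $\vec S$.
\end{Def}

\begin{Def}
For $\gamma\leq\lambda$, a condition of $Q_\gamma$ is a skeleton together with a
segment over it whose domain is a subset of $\gamma$ and, if $\gamma>0$, contains
$0$. We use the same letter for a condition and its segment. We set $q\leq p$ if
$q\leq_Rp$ for some refinement $R$. Finally, $Q=Q_\lambda$.
\end{Def}

We can \emph{raise the clock} of a state by forgetting the transitions for words
that start too early. This strengthens a condition. We write
$\vec P\leq^*_R\vec S$ if $\vec P\leq^0_R\vec S$ holds once the clocks of $\vec P$
are raised far enough.

\begin{Lem}\label{lem:order}
\begin{enumerate}
\item\label{or:transfer} If $\vec P\leq^0_R\vec S$ and $h$ leads from $\vec P$ to
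$\vec P'$, then some evolution $g$ with $g_\rho\in R(h_\rho)$ leads from $\vec S$
to an $\vec S'$ with $\vec P'\leq^0_R\vec S'$.
\item\label{or:trans} $\vec P\leq^0_{R'}\vec S\leq^0_R\vec U$ implies
$\vec P\leq^0_{R\circ R'}\vec U$. The same holds for $\leq$ and for $\leq^*$.
Moreover, $\leq^*_R$ depends on $R$ only up to $=^*$.
\item\label{or:lift} For each state $P$ over $\bT$ and each $R:\bT'\to\bT$ there
is a state $P'\sim_R(P)$ with the same domain. We call it a \emph{lift} of $P$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) is an induction on the rules. For (E4) we use that $R$ preserves $<$.

(2) By (1), the relation ``$P\sim_{R'}\vec S\leq^0_R\vec U$ for some $\vec S$''
is an $R\circ R'$-simulation. This gives the claim for $\leq^0$, and another
application of (1) gives it for $\leq$. If the clocks of $\vec P$ are high, then
only words of high levels occur in simulating $\vec P$. So in this case neither a
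finite change of $R'$ nor a given increase of the clocks of $\vec S$ affects
$\vec P\leq^0_{R'}\vec S$. This gives the claims on $\leq^*$.

(3) Choose $\varphi(\nu)\in R(\nu)$ wherever possible, and extend $\varphi$ to
words. The new states are the pairs $(S,c)$, where $S$ is an old state and the
clock $c$ is so large that from level $c$ on, $\varphi$ is defined and produces
no level below the clock of $S$. Domain and value are those of $S$, and
$(S,c)\cdot w$ is $S\cdot\varphi(w)$ with sufficiently large clocks.
\end{proof}

So $Q$ is a nonempty preorder. For a generic filter $G$ and $\rho<\lambda$, let
$a_\rho$ be the union of the values of all states with leader $\rho$ in the
segments of conditions in $G$.

\begin{Lem}\label{lem:tower}
The sets $a_\rho$ are infinite and pairwise different, and
$a_\sigma\subseteq^*a_\rho$ for $\rho<\sigma<\lambda$.
\end{Lem}

\begin{proof}
Given $p$ and $\xi$, a late step makes $\min(\dom(p)\setminus\xi)$ a leader, if
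it exists. If $\xi\notin\dom(p)$, we can then insert $[\xi]$ into the segment; it
is simulated by the empty segment. So densely many conditions have any given
finitely many ordinals as leaders. Further late steps show that $a_\rho$ is
infinite.

Let $\rho<\sigma$ be leaders of both $p$ and $q$, where $q\leq p$ via the
evolution $h$. Whatever the value of $\sigma$ gains from $p$ to $q$ lies in
$h_\sigma^+\subseteq h_\rho^-$, hence in the new value of $\rho$. So
$a_\sigma\subseteq^*a_\rho$. A late step of just the states below $\sigma$ puts a
point into $a_\rho$ which, by~\ref{facts:ev}(\ref{ev:clock}), can never enter
$a_\sigma$.
\end{proof}

\subsection{Pieces and types}\label{ss:types}

Until the end of Section~\ref{ss:proper} we fix a countable
$M\prec H(\theta)$, with $\theta$ large and $\lambda\in M$, and a condition
$p\in Q\cap M$. The elements of $M\cap(\lambda+1)$ are called \emph{cuts}.

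For a skeleton $\bT$, let $Q_\gamma(\bT)$ consist of the pairs $(r,R)$ where
$r\in Q_\gamma$ and $R$ is a refinement from the skeleton of $r$ to $\bT$. Set
$(r',R')\leq(r,R)$ if $r'\leq_{R''}r$ for some $R''$ with $R'=^*R\circ R''$.

We make three choices.
\begin{itemize}
\item We choose skeletons $\bT^k\in M$, where $\bT^0$ is the skeleton of $p$, and
refinements $\bT^{k+1}\to\bT^k$ in $M$. Their compositions are called
$R_{k,l}:\bT^l\to\bT^k$. By bookkeeping we arrange that every open dense subset
of $Q_0(\bT^k)$ in $M$ contains $(\bT^l,R_{k,l})$ for some $l\geq k$.
\item A state in $M$ over $\bT^k$ is said to have \emph{stage} $k$. For each of
them we fix a lift in $M$ of stage $k+1$. Iterating, we get lifts $P^l$ for all
$l\geq k$.
\item We choose a skeleton $\bT^*$ whose $n$-th creature $T^*_n$ is a creature of
$\bT^n$. For $\nu\in T_n^*$ let $R_{k,*}(\nu)$ be $R_{k,n}(\nu)$ if $k\leq n$, and
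empty otherwise. By taking each $T_n^*$ late enough in $\bT^n$, we ensure that
each $R_{k,*}:\bT^*\to\bT^k$ is a refinement. We also ensure, for each of the
countably many states $P$ above, that for all large $n$ the segment $P^n\cdot\nu$
is defined for all $\nu\in T_n^*$.
\end{itemize}
Note that $R_{k,*}=^*R_{k,l}\circ R_{l,*}$.

\begin{Def}
\begin{itemize}
\item A \emph{cell} is a set $M\cap[\alpha,\beta)$ for cuts $\alpha<\beta$. We
just write $[\alpha,\beta)$.
\item A \emph{piece} consists of a cell $[\alpha,\beta)$, a stage, a state of
this stage with leader $\alpha$ and domain inside the cell, and a \emph{log}. The
log is a step function, with finitely many steps, from the cell to the words of
$\bT^*$.
\item A \emph{row} over a cell $C$ is a finite sequence of pieces whose cells
partition $C$ in increasing order. The endpoints of these cells are its
\emph{joints}. $\Omega(C)$ is the set of rows over $C$, and
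$\Omega_\gamma=\Omega([0,\gamma))$. The set $\Omega_0$ contains just the empty row.
\item If all stages in a row $t$ are at most $l$, then $t^l\in M$ is the segment
formed by the lifts of its states to stage $l$.
\item A \emph{pattern} is an arbitrary finite sequence of pieces; their cells may
overlap or repeat.
\end{itemize}
\end{Def}

There are only countably many pieces. A segment of one stage with first leader
$\alpha$ and domain inside $[\alpha,\beta)$, together with a log, determines a
row over $[\alpha,\beta)$: each cell extends to the next leader.

\begin{Def}
We consider two operations on finite sequences of rows.
\begin{itemize}
\item A \emph{move} at level $n$ takes an initial part $\pP_1,\dots,\pP_i$ of the
list of all pieces of all the rows, and a chain $\nu_1<\dots<\nu_i$ in $T_n^*$.
It replaces the state $P_j$ of $\pP_j$ by the segment $P_j^n\cdot\nu_j$ and adds
$\nu_j$ to the log on the cell of $\pP_j$. We require that these segments are
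defined and that $n$ exceeds all levels in the logs of the $\pP_j$.
\item A \emph{replacement} takes a consecutive part $t$ of a row that has already
taken part in a move. It replaces $t$ by a row of a single stage $l'$, over the
same cell and with the same log, whose segment is $\leq^0_{R_{l,l'}}t^l$ for some
$l\leq l'$.
\end{itemize}
An \emph{outcome} of a pattern $(\pP_1,\dots,\pP_r)$ is a sequence
$(t_1,\dots,t_r)$ of rows obtained from the one-piece rows $(\pP_i)$ by finitely
many operations. For $\rho$ in the cell of $t_i$, the \emph{new log} $g_{i,\rho}$
is the word that was added to the log at $\rho$. The \emph{new set} of $t_i$ is
$B_i=\bigcup_\rho g_{i,\rho}^+$.
\end{Def}

A row is also a pattern. We regard its outcomes as rows over the same cell, by
concatenation. The following is immediate from the definitions.

\begin{Facts}\label{facts:out}
\begin{enumerate}
\item An outcome of an outcome is an outcome. An outcome of a pattern restricts
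to an outcome of each subsequence.
\item\label{out:mon} $g_{i,\rho}\leq g_{i,\sigma}$ for $\rho<\sigma$, and
$g_{i,\rho}<g_{j,\sigma}$ for $i<j$. In particular
$B_1\supseteq B_2\supseteq\cdots$.
\item\label{out:val} If $\alpha$ is the leader of $\pP_i$, then its value gains a
set between $g_{i,\alpha}^-$ and $g_{i,\alpha}^+$.
\end{enumerate}
\end{Facts}

A row $t$ \emph{refines} a segment $\vec S$ over $\bT^l$ if
$\vec S=\vec S_1\cat\cdots\cat\vec S_r$, where the $i$-th piece of $t$ has a stage
$k_i\geq l$ and a state $P_i\sim_{R_{l,k_i}}\vec S_i$.

\begin{Lem}\label{lem:sound}
Assume that $t$ refines $\vec S$ over $\bT^l$, and that $t'$ is an outcome of $t$
with new logs $g_\rho$. Then $t'$ refines the end of an evolution $h$ of $\vec S$
with $h_\rho\in R_{l,*}(g_\rho)$.
\end{Lem}

\begin{proof}
By (E3) it is enough to consider one operation. After lifting, or after a
replacement, the row still refines $\vec S$, by
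Lemma~\ref{lem:order}(\ref{or:trans}). In a move, the simulations provide
evolutions of the $\vec S_j$ with words in $R_{l,n}(\nu_j)$. Since the $\nu_j$
increase strictly, (E4) applies.
\end{proof}

\begin{Def}
\begin{itemize}
\item Let $u\in Q_\gamma\cap M$ have skeleton $\bT^l$. A row $t\in\Omega_\gamma$
is \emph{below} $u$ if it refines the end of an evolution of $u$.
\item $\fD_\gamma$ is the countable family of all open dense subsets of the
forcings $Q_\gamma(\bT^k)$, $k\in\omega$, that belong to $M$.
\item $t$ \emph{meets} such a set $\cD\subseteq Q_\gamma(\bT^k)$ if $t$ is below
some $u$ as above with $l\geq k$ and $(u,R_{k,l})\in\cD$.
\end{itemize}
\end{Def}

If $t$ is below $u$, then so are all its outcomes, by Lemma~\ref{lem:sound}; and
$t^m\leq_{R_{l,m}}u$ for all large $m$. The empty row meets every member of
$\fD_0$. An open dense $\cD\subseteq Q$ in $M$ is identified with the member
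$\{(r,R)\in Q(\bT^0):r\in\cD\}$ of $\fD_\lambda$.

\begin{Def}
A \emph{type} for a pattern is an ultrafilter on its outcomes such that, for each
$m$, almost all outcomes have no level below $m$ in their new logs. (``Almost
all'' always refers to the ultrafilter at hand.)
\begin{itemize}
\item The type is \emph{full} if almost always all new logs are nonempty, and if
for each $i$ and each $\xi$ in the $i$-th cell, $\xi$ is almost always a leader
in $t_i$.
\item The type is \emph{chromatic} if for each $i$ and each function $A$ with
values in $\mathcal P(\omega)$, almost always $B_i$ is contained in or disjoint
from $A(t_1,\dots,t_{i-1})$.
\item A \emph{system} $x$ assigns a full chromatic type $x(s)$ to each pattern
$s$. It has to be \emph{coherent}: $x(s)$ projects to $x(s')$ for each
subsequence $s'$ of $s$.
\end{itemize}
\end{Def}

The types for a pattern form a compact space. Being full and being chromatic are
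closed properties, and they are preserved by projections to subsequences. So the
systems form a compact space as well.

\begin{Lem}\label{lem:system}
\begin{enumerate}
\item\label{sy:coh} Let $X_s$ be a full chromatic type for each pattern $s$. Then
there is a system $x$ such that each $x(s)$ is a limit of projections of types
$X_{s'}$ to subsequences equal to $s$.
\item There is a system.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Let $(\pP_i)_{i\in\omega}$ list each piece infinitely often. For each piece,
fix a nonprincipal ultrafilter on the set of its positions. Put
\[
  x(\pQ_1,\dots,\pQ_r)=\lim_{i_1}\cdots\lim_{i_r}\lim_N\
  \pi_{i_1,\dots,i_r}\bigl(X_{(\pP_0,\dots,\pP_N)}\bigr).
\]
Here $i_j$ runs along the ultrafilter of $\pQ_j$, the number $N$ runs along a
fixed nonprincipal ultrafilter, and $\pi$ denotes projection. Projections are
continuous, and omitting $\pQ_j$ makes the $j$-th limit vacuous. So $x$ is
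coherent.

(2) By (1) and compactness, it is enough to find an outcome of a given pattern
that satisfies finitely many of the requirements on a full chromatic type. These
mention finitely many ordinals $\xi$ and functions $A$. Take a high level $n$.
For $\nu\in T_n^*$, let $t_i(\nu)$ result from moving the $i$-th piece with $\nu$
and then inserting $[\xi]$ for those of the given $\xi$ in its cell that are not
in its domain. By (A3) this insertion is a replacement, and all the given $\xi$
in the cell become leaders. As $\nor(T_n^*)$ is large, we can successively choose
$\nu_1<\nu_2<\cdots$ so that $\nu_i^+$ is not split by any of the given sets
$A(t_1(\nu_1),\dots,t_{i-1}(\nu_{i-1}))$.
\end{proof}

Let $x$ be a system, $s$ a pattern and $\pP$ a piece. We define an ultrafilter
$\dot x(s)$ on the pairs $(t,z)$, where $t$ is an outcome of $s$ and $z\in\omega$:
\begin{equation}\label{eq:pointed}
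  \cA\in\dot x(s)\quad\text{iff}\quad
  \{t\}\times B\subseteq\cA\text{ for $x(s\cat\pP)$-almost all }(t,t'),
\end{equation}
where $B$ is the new set of $t'$. This is an ultrafilter because $x(s\cat\pP)$ is
full and chromatic. It does not depend on $\pP$: by coherence and
\ref{facts:out}(\ref{out:mon}), applied to $s\cat\pP\cat\pP'$, the ultrafilter
defined from $\pP$ is contained in the one defined from $\pP'$.

\subsection{Bigness: Idempotent types}

To glue creatures we have to compose types. A composition of chromatic types need
not be chromatic, since the two parts of a new set may get different colors. The
purpose of this subsection is to get around this.

\begin{Def}
A \emph{shape} is a finite sequence $\vec C$ of cells, and
$\Omega(\vec C)=\prod_i\Omega(C_i)$. A \emph{kernel} $X$ on $\vec C$ assigns to
each $s\in\Omega(\vec C)$ a type $X(s)$ for the pattern of all pieces of $s$. We
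regard $X(s)$ as an ultrafilter on $\Omega(\vec C)$. The product of kernels is
given by
\[
  A\in(XY)(s)\quad\text{iff}\quad\{t:A\in Y(t)\}\in X(s).
\]
\end{Def}

The kernels on $\vec C$ form a compact Hausdorff semigroup with identity, in
which each map $X\mapsto XY$ is continuous. By the Ellis--Numakura lemma
\cite[Theorem~2.5]{HS}, every nonempty closed subsemigroup of such a semigroup
contains an idempotent. We write $\langle Y\rangle$ for the least closed
subsemigroup containing $Y$. The kernels with only full types form a two-sided
ideal.

A system $x$ gives a kernel $x_{\vec C}$ on each shape. For a cut $\gamma$, let
$x_\gamma$ be the resulting kernel on $\Omega_\gamma$. If a function $b$ selects a
joint $b(s)$ of each $s\in\Omega_\gamma$, then $x_b$ is the kernel that applies
$x$ to the pieces below $b(s)$ and leaves the others unchanged. In the same sense
we write $x_\beta(s)$ for a joint $\beta$ of $s$. For $\gamma>0$, the kernel
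$x_\gamma^-$ applies $x$ to all pieces but the last.

\begin{Def}
Let $\gamma>0$ be a cut. The system $x$ is
\begin{itemize}
\item \emph{stable} at $\gamma$, if
$x_\gamma x_\gamma=x_\gamma^-x_\gamma=x_\gamma x_\gamma^-=x_\gamma$;
\item \emph{generic} at $\gamma$, if for all $s\in\Omega_\gamma$ and
$\cD\in\fD_\gamma$, almost every outcome of $s$ meets $\cD$;
\item \emph{almost generic} at $\gamma$, if for all such $s$ and $\cD$, almost
every outcome can be turned into a row that meets $\cD$ by one replacement inside
the last cell of $s$.
\end{itemize}
Every system counts as stable and generic at $0$.
\end{Def}

Stability and genericity at $\gamma$ depend only on the kernels $x_\beta$ with
$\beta\leq\gamma$.

\begin{Lem}\label{lem:absorb}
Let $x$ be stable at all cuts below $\gamma$, and let $b$ select joints on
$\Omega_\gamma$.
\begin{enumerate}
\item If $b<\gamma$ everywhere, then $x_bx_\gamma^-=x_\gamma^-=x_\gamma^-x_b$.
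\item If $x$ is also stable at $\gamma$, then $x_bx_\gamma=x_\gamma=x_\gamma x_b$.
\end{enumerate}
\end{Lem}

\begin{proof}
We use induction on $\gamma$. The kernels in (1) leave the last piece unchanged.
On the rows with a fixed last piece, with leader $\alpha$, the kernel
$x_\gamma^-$ acts as $x_\alpha$. So (1) follows from (2) for $\alpha$.

If $b<\gamma$ everywhere, then
$x_\gamma x_b=x_\gamma x_\gamma^-x_b=x_\gamma x_\gamma^-=x_\gamma$, and
symmetrically $x_bx_\gamma=x_\gamma$. If $b=\gamma$ everywhere, then (2) is
idempotence. The general case follows, since $(x_\gamma x_b)(s)$ depends on $b$
only modulo $x_\gamma(s)$, and $(x_bx_\gamma)(s)$ depends only on $b(s)$.
\end{proof}

Let $\pi$ be the projection to a subsequence of a shape. A kernel $X$
\emph{induces} $X'$ on this subsequence if $\pi(X(s))=X'(\pi(s))$ for all $s$.
This relation is closed and respects products. A \emph{$\beta$-path} is a
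subsequence whose cells partition $[0,\beta)$ in increasing order. The projection
to a $\beta$-path is regarded as a map into $\Omega_\beta$.

A \emph{pointed kernel} $F$ on $\vec C$ assigns an ultrafilter on
$\Omega(\vec C)\times\omega$ to each $s\in\Omega(\vec C)$. An example is $\dot x$.
Kernels act associatively on pointed kernels from both sides:
\begin{align*}
 \cA\in(ZF)(s)&\quad\text{iff}\quad\{t:\cA\in F(t)\}\in Z(s),\\
 \cA\in(FZ)(s)&\quad\text{iff}\quad
   \bigl\{(t,z):\{t':(t',z)\in\cA\}\in Z(t)\bigr\}\in F(s).
\end{align*}
A kernel $Y$ on $\vec C\cat C$ \emph{lies over} $(X,F)$ if it induces $X$ on
$\vec C$ and has the following property. For all $(s,s')$ and all $\cA\in F(s)$,
$Y(s,s')$-almost all $(t,t')$ satisfy $\{t\}\times B\subseteq\cA$. Here $B$ is the
union of the new sets of the pieces of $s'$; it may be empty. A kernel on
$\vec C$ also acts on $\vec C\cat C$, leaving the last row unchanged.

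\begin{Lem}\label{lem:over}
\begin{enumerate}
\item If $Y$ lies over $(X,F)$, and $Z,Z'$ are kernels on $\vec C$, then $ZYZ'$
lies over $(ZXZ',ZFZ')$.
\item If $XX=X$ and $XF=F=FX$, then the kernels over $(X,F)$ form a closed
subsemigroup.
\end{enumerate}
\end{Lem}

\begin{proof}
Let $Y$ lie over $(X,F)$, and let $Y'$ induce $X'$ on $\vec C$. In a product, the
set $B$ is the union of the contributions of the two factors.

Consider $Y'Y$ and $\cA\in(X'F)(s)$. For almost all intermediate $t_1$ we have
$\cA\in F(t_1)$. So almost always $(t,z)\in\cA$ for all $z$ contributed by $Y$,
where $t$ is the final outcome on $\vec C$.

Now consider $YY'$ and $\cA\in(FX')(s)$. Almost always, each $z$ contributed by
$Y$ satisfies $\{t:(t,z)\in\cA\}\in X'(t_1)$. There are only finitely many such
$z$, so we can intersect these sets and reach the same conclusion.

Both claims follow. Closedness is clear from the definition.
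\end{proof}

\begin{Lem}\label{lem:big}
Let $\gamma>0$ be a cut, and let $x$ be stable at all cuts below $\gamma$.
\begin{enumerate}
\item There is a system $x'$ which is stable at $\gamma$, with $x'_\beta=x_\beta$
for all $\beta<\gamma$. If $x$ is generic at $\gamma$, then $x'$ can be chosen
generic at $\gamma$ as well.
\item If $x$ is almost generic at $\gamma$, then there is a system $x'$ which is
generic at $\gamma$, with $x'_\beta=x_\beta$ for all $\beta<\gamma$.
\end{enumerate}
\end{Lem}

\begin{proof}
{\bf (a) The target.}
In case (1), put $y=x_\gamma^-x_\gamma x_\gamma^-$. The closed subsemigroup
$\langle y\rangle y$ contains an idempotent $w_0y$, with
$w_0\in\langle y\rangle$. Let $w=w_0yw_0$ and $e=yw$. Then $e$ is an idempotent in
$\langle y\rangle$. By Lemma~\ref{lem:absorb}, $x_\gamma^-$ is idempotent. So
$x_\gamma^-e=e$. Also $ex_\gamma^-=e$, since $\{X:Xx_\gamma^-=X\}$ is a closed
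subsemigroup containing $y$. If $x$ is generic at $\gamma$, then all types of $e$
concentrate on the rows meeting any given $\cD\in\fD_\gamma$, since the kernels
with this property form a closed two-sided ideal. So it is enough to get
$x'_\gamma=e$.

In case (2), by compactness it is enough to get genericity for a fixed finite
family $\fD\subseteq\fD_\gamma$.

We will find, for each shape $\vec C$, kernels $X,Z,Z'$ such that:
\begin{itemize}
\item[(i)] $X=XX=Zx_{\vec C}Z'$. In particular, all types of $X$ are full.
\item[(ii)] $X(s)$ is chromatic whenever each row of $s$ is a single piece.
\item[(iii)] For $\beta<\gamma$, each of $X,Z,Z'$ induces $x_\beta$ on every
$\beta$-path.
\item[(iv)] In case (1), $X$ induces $e$ on every $\gamma$-path. In case (2), the
projection of any $X(s)$ to any $\gamma$-path concentrates on rows that meet all
$\cD\in\fD$.
\end{itemize}
This is enough. Regard each pattern $s$ as a sequence of one-piece rows, take the
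kernel $X$ of its shape, and apply Lemma~\ref{lem:system}(\ref{sy:coh}) to the
types $X(s)$.

{\bf (b) Adding a cell.}
We use induction on the length of the shape; the empty shape is trivial. Let
$X,Z,Z'$ be given for $\vec C$, and let $C=[\alpha,\beta)$ be a further cell.
Replacing $Z$ by $XZ$ and $Z'$ by $Z'X$, we may assume $XZ=Z$ and $Z'X=Z'$. Then
$F=Z\dot xZ'$ satisfies $XF=F=FX$. Let $H$ be the closed semigroup of the kernels
over $(X,F)$.

Write $x^+$ for $x_{\vec C\cat C}$, and $x^-$ for the kernel on $\vec C\cat C$
that applies $x$ to all pieces but the last. By~\eqref{eq:pointed}, coherence
and~\ref{facts:out}(\ref{out:mon}), both lie over $(x_{\vec C},\dot x)$. So
$Y^\pm=Zx^\pm Z'$ belong to $H$. Put
\[
  Y=Y_0Y^-Y^+Y^-,
\]
where $Y_0$ is the identity, except in case (2) with $\beta=\gamma$.

In that case, consider a $\gamma$-path ending with the new cell, and a
$\cD\in\fD$. Let $x^\circ(s)$ be the image of $x^+(s)$ under a replacement, inside
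the cell of the last piece of $s$, that makes the row on this path meet $\cD$.
Such a replacement exists almost always, by coherence and almost genericity. It
changes no log and no row on $\vec C$. So $x^\circ$ lies over
$(x_{\vec C},\dot x)$. Let $Y_0$ be the product of the kernels $Zx^\circ Z'$ for
all these finitely many paths and sets $\cD$.

In every case $Y\in H$, and so $\langle Y\rangle\subseteq H$.

Assume $\beta\leq\gamma$, and consider a $\beta$-path ending with the new cell.
The rest of it is an $\alpha$-path, and $\alpha<\gamma$. So $Z$ and $Z'$ act on it
as $x_\alpha$, while $x^+$ and $x^-$ induce $x_\beta$ and $x_\beta^-$. By
Lemma~\ref{lem:absorb}(1),
\begin{equation}\label{eq:face}
  Y^-\text{ induces }x_\beta^-,\quad\text{and}\quad
  Y^-Y^+Y^-\text{ induces }x_\beta^-x_\beta x_\beta^-.
\end{equation}
The last kernel is $x_\beta$ if $\beta<\gamma$. It is $y$ in case (1) with
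$\beta=\gamma$.

{\bf (c) The new idempotent.}
In case (1) with $\beta=\gamma$, consider the pairs
$(W,w')\in\langle Y\rangle\times\langle y\rangle$ such that $W$ induces $w'$ on
all paths ending with the new cell. They form a compact semigroup containing
$(Y,y)$. So their second coordinates exhaust $\langle y\rangle$. Pick a $W$ that
is paired with $w$, and let $K$ be the closed semigroup of the kernels paired
with $e$. In all other cases, put $W=Y$ and $K=\langle Y\rangle$.

Now $YW\in K$, so $KYW$ is a closed subsemigroup of $K$. It contains an
idempotent $X_1=Z_0YW$, with $Z_0\in K$. Then $X_1=Z_1x^+Z_1'$ for
\[
  Z_1=Z_0Y_0Y^-Z\qquad\text{and}\qquad Z_1'=Z'Y^-W.
\]
This is (i). We get (ii) because $X_1$ lies over $(X,F)$ and each $F(s)$ is an
ultrafilter. On the paths inside $\vec C$, (iii) and (iv) are inherited, since all
members of $H$ induce $X$ on $\vec C$.

It remains to look at the paths ending with the new cell. If $\beta<\gamma$, then
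by~\eqref{eq:face} every member of $\langle Y\rangle$ induces $x_\beta$, and by
Lemma~\ref{lem:absorb} so do $Z_1$ and $Z_1'$. If $\beta=\gamma$, then in case (1)
we have $X_1\in K$. In case (2), each $x^\circ$ is a factor of $X_1$, and meeting
$\cD$ is inherited by outcomes. So (iv) holds.
\end{proof}

\subsection{From types to creatures}\label{ss:extract}

We now turn a system into a condition. The data are:
\begin{itemize}
\item a cut $\gamma>0$, a system $x$ that is stable at all cuts $\leq\gamma$, and
a row $s\in\Omega_\gamma$;
\item colorings $\chi_k$ ($k\in\omega$) of $\Omega_\gamma$, each with finitely
many colors;
\item sets $A_t\subseteq\omega$ for $t\in\Omega_\gamma$.
\end{itemize}
Data that are not specified in an application are arbitrary. For a joint $\beta$
of $t$, let $\chi_k(t,\beta)$ be the color of $x_\beta(t)$-almost all rows. Call
$t$ \emph{positive} if $\{(t',z):z\in A_{t'}\}\in\dot x(t)$. We fix enumerations
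of $M\cap\gamma$ and of each $\fD_\beta$.

We construct creatures $U_n$ and finite sets $\Sigma_n\subseteq\Omega_\gamma$,
starting with $\Sigma_0=\{s\}$. At step $n$, let $m_n$ be the maximum of $n$ and
of all numbers in the sets of $U_0,\dots,U_{n-1}$. Let $\Pi_n$ list the pieces
that occur in $\Sigma_n$, with weakly increasing leaders. Consider the pattern
that consists of $n+1$ copies of $\Pi_n$, called \emph{rounds}.

An outcome of this pattern assigns, in each round, a row to each piece of
$\Pi_n$. Take $t\in\Sigma_n$, a joint $\beta$ of $t$, and a weakly increasing
choice of rounds for the pieces of $t$ below $\beta$. Replacing these pieces by
the assigned rows, we get a row $t'$. We call it a \emph{successor} of $t$ of
\emph{height} $\beta$. By coherence, the type given by $x$ to the whole pattern
projects to $x_\beta(t)$ under this map.

We claim that almost every outcome satisfies the following, for all the finitely
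many ways of forming $t'$:
\begin{itemize}
\item[(C1)] All new logs are nonempty. Their levels are at least $n$, and larger
than all levels used at earlier steps. If one of the first $n$ ordinals lies in
the cell of a piece, then it is a leader in all rows assigned to that piece.
\item[(C2)] $\chi_k(t',\beta')=\chi_k(t,\max(\beta,\beta'))$ for all $k\leq m_n$
and all joints $\beta'$ of $t'$.
\item[(C3)] If $x$ is generic at $\beta$, then the part of $t'$ below $\beta$
meets the first $n$ members of $\fD_\beta$.
\item[(C4)] If $\beta=\gamma$ and $t$ is positive, then $A_{t'}$ contains the new
set of every row in a round later than those used for $t'$.
\end{itemize}
Indeed, (C1) is fullness, (C3) is genericity, and (C4) follows
from~\eqref{eq:pointed}. In (C2), the joints $\beta'>\beta$ are joints of $t$, and
for them we use $x_\beta x_{\beta'}=x_{\beta'}$. If (C2) failed almost always at
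some joint $b(t')\leq\beta$, this would contradict $x_\beta x_b=x_\beta$. Both
identities hold by Lemma~\ref{lem:absorb}.

Call an outcome \emph{good} if it satisfies (C1)--(C4). By downward recursion,
call a proper initial part of an outcome good if, for each coloring of $\omega$
with $n+1$ colors, it has a good extension by one row whose new set is
monochromatic.

The empty sequence is good. Otherwise, choose a witnessing coloring for each bad
proper initial part. As the type is chromatic, almost every outcome answers all
these colorings with monochromatic new sets. All initial parts of such an outcome
are bad, including the outcome itself, a contradiction.

The space of colorings is compact and new sets are finite. So at each good
initial part, finitely many extensions suffice. We obtain a finite tree of good
sequences. Let $U_n$ consist of its members that have a positive number of
complete rounds and no further rows, ordered by extension. For $\nu\in U_n$, we
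use the last round of $\nu$ to define:
\begin{itemize}
\item $\pP\cdot\nu$ is the row assigned to the piece $\pP$,
\item $R(\nu)$ is the set of all new logs,
\item $\nu^-=\bigcap_{g\in R(\nu)}g^-$ and $\nu^+=\bigcup_{g\in R(\nu)}g^+$.
\end{itemize}
By~\ref{facts:out}(\ref{out:mon}) and (C1), $U_n$ is a creature, and $\nu^+$ is
the new set of the first row of the round. So $\nor(U_n)>n$. Let $\Sigma_{n+1}$
consist of all successors of members of $\Sigma_n$ that are given by the tree,
that is, by weakly increasing nodes of $U_n$. From now on, ``successor'' refers
to these. Height $0$ is allowed, so $\Sigma_n\subseteq\Sigma_{n+1}$.

This defines a skeleton $\bU$ and a refinement $R:\bU\to\bT^*$. We define an
automaton over $\bU$. Its states are the pairs $(\pP,c)$ with $\pP$ in $\Pi_c$.
The domain is the cell of $\pP$, the value is that of the state of $\pP$, and the
clock is $c$. A word $w$ acts level by level: at level $n$, every current piece
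$\pQ$ is replaced by $\pQ\cdot w(n)$. The resulting pieces get the clock
$\max(\dom(w))+1$. Then (A2) follows from~\ref{facts:out}(\ref{out:val}), and
(A3) from (C1).

The \emph{extracted condition} $q\in Q_\gamma$ consists of the states $(\pP,0)$
for the pieces $\pP$ of $s$. We put $R_{l,q}=R_{l,*}\circ R$.

A \emph{run} is a sequence $(t_n)_{n\in\omega}$ such that $t_0=s$ and $t_{n+1}$
is a successor of $t_n$ given by $U_n$, of a height $\beta_n$ which is $0$ for all
large $n$. The eventual value of $t_n$ is the \emph{final row}.

\begin{Lem}\label{lem:extract}
\begin{enumerate}
\item\label{ex:run} Each evolution $h$ of $q$ determines a run, which uses the
nodes $h_\rho(n)$ at level $n$. Its final row consists of the pieces in the end
of $h$.
\item\label{ex:color} Let $t$ be the final row of a run. If $\beta_j=\gamma$ for
some $j\geq n$, then $\chi_k(t)=\chi_k(t_n,\gamma)$ for all $k\leq m_n$.
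\item\label{ex:sim} If $\pP$ is a piece of $\Pi_c$ with state $P$ of stage at
most $l$, and $l\leq c$, then $(\pP,c)\sim_{R_{l,q}}(P^l)$.
\item\label{ex:below} Let $r\leq_{R'}q$ via an evolution with final row $t$, and
let $l$ bound the stages of $t$. Then $r\leq^*_{R_{l,q}\circ R'}t^l$. The same
holds for the parts below a common leader of $r$ and $t$, and for the parts from
this leader on.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) By induction on the rules, the end of any evolution in this automaton is
obtained by applying the nodes $h_\rho(n)$ level by level, and $h_\rho(n)$ is
constant on each current piece. By~\ref{facts:ev}(\ref{ev:mon}), at each level an
initial part of the row moves, with weakly increasing nodes.

(2) Let $\beta_j^*=\max_{i\geq j}\beta_i$. A successor has new joints only below
its height, so $\beta_j^*$ is a joint of $t_j$. By (C2), $\chi_k(t_j,\beta_j^*)$
is the same for all $j\geq n$. For $j=n$ it is $\chi_k(t_n,\gamma)$, and for
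large $j$ it is $\chi_k(t,0)=\chi_k(t)$.

(3) For $c'\geq l$, relate $(\pP',c')$ to a segment $\vec S$ over $\bT^l$ if
$\pP'$ refines $\vec S$; here we first lift $\pP'$ to stage $l$ if its stage is
lower. A transition by $w$ produces an outcome of $\pP'$ with new logs in $R(w)$.
Its first operation is a move at a level $\geq l$, so the preliminary lift does
not change the result. By Lemma~\ref{lem:sound}, this relation is an
$R_{l,q}$-simulation.

(4) follows from (3) and Lemma~\ref{lem:order}(\ref{or:trans}).
\end{proof}

We will often use the following consequence of
Lemma~\ref{lem:order}(\ref{or:transfer}). Suppose that $r\leq q$ via an evolution
$h$. A late step of $r$ continues $h$ by nonempty words of high levels.
By~\ref{facts:ev}(\ref{ev:mon}), the new run has height $\gamma$ at one of these
levels. Similarly, if $\alpha$ is a leader of both $r$ and $q$, then a late step
of the part of $r$ below $\alpha$ produces a high level of height $\alpha$, and it
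does not change the final row from $\alpha$ on.

\subsection{Properness}\label{ss:proper}

\begin{Lem}\label{lem:almost}
Let $\gamma>0$ be a cut. If $x$ is stable at all cuts $\leq\gamma$ and generic at
all cuts $<\gamma$, then $x$ is almost generic at $\gamma$.
\end{Lem}

\begin{proof}
Fix $s\in\Omega_\gamma$ with last cell $[\alpha,\gamma)$, and fix
$\cD\subseteq Q_\gamma(\bT^k)$ in $\fD_\gamma$. Call a row with joint $\alpha$
\emph{ripe} if a replacement of its part over $[\alpha,\gamma)$ makes it meet
$\cD$. Suppose that almost no outcome of $s$ is ripe. Extract $q$ from $s$, with
$\chi_0$ recording ripeness. By Lemma~\ref{lem:extract}(\ref{ex:color}),
\begin{equation}\label{eq:unripe}
  \text{no run with a level of height $\gamma$ has a ripe final row.}
\end{equation}

As $\cD$ is open dense, there is an $r\leq_{R'}q$ with
$(r,R_{k,q}\circ R')\in\cD$. After a late step, $\alpha$ is a leader of $r$, and
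the corresponding run has a level of height $\gamma$. Split $r$ and the final row
at $\alpha$, as $r_-\cat r_+$ and $t_-\cat t_+$. Let $l\geq k$ bound the stages
of $t_+$.

Let $\cE_1$ be the set of all $(u,S)\in Q_\alpha(\bT^l)$ for which there is a
segment $u'$ over the skeleton of $u$, with first leader $\alpha$ and with domain
contained in $\gamma$, such that
\[
  u'\leq^*_S(t_+)^l\qquad\text{and}\qquad(u\cat u',R_{k,l}\circ S)\in\cD.
\]
This set belongs to $M$. It is open, since we can lift $u'$ along any further
refinement. Let $\cE$ consist of $\cE_1$ and of all conditions with no extension
in $\cE_1$. Then $\cE\in\fD_\alpha$.

By (C3), after a late step of $r_-$ we may assume that $t_-$ meets $\cE$. (For
$\alpha=0$ this holds anyway.) This step changes neither $r_+$ nor $t_+$. So
$t_-$ is below some $u\in M$ with skeleton $\bT^{l'}$ and $(u,R_{l,l'})\in\cE$.

Raise the clocks of $r_-$. By Lemma~\ref{lem:extract}(\ref{ex:below}), the pair
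$(r_-,R_{l,q}\circ R')$ then extends $(u,R_{l,l'})$, and it belongs to $\cE_1$
with witness $r_+$. Hence $(u,R_{l,l'})\in\cE_1$. By elementarity there is a
witness $u'\in M$, and by raising its clocks we get
$u'\leq^0_{R_{l,l'}}(t_+)^l$. Replacing $t_+$ by $u'$ gives a row below
$u\cat u'$, and this row meets $\cD$. So $t_-\cat t_+$ is ripe,
contradicting~\eqref{eq:unripe}.
\end{proof}

\begin{Cor}\label{cor:system}
There is a system that is stable and generic at all cuts.
\end{Cor}

\begin{proof}
We determine $x_\gamma$ by induction on the cuts $\gamma$, such that the kernels
chosen so far belong to some system that is stable and generic up to $\gamma$. At
$\gamma>0$, compactness gives a system with the prescribed $x_\beta$ for all
$\beta<\gamma$. By Lemma~\ref{lem:big}(1) we make it stable at $\gamma$. By
Lemma~\ref{lem:almost} it is then almost generic at $\gamma$. By
Lemma~\ref{lem:big}(2) we make it generic at $\gamma$. A second use of
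Lemma~\ref{lem:big}(1) restores stability and keeps genericity.
\end{proof}

From now on, $x$ is such a system, and $s\in\Omega_\lambda$ is the row of stage
$0$ given by $p$, with empty log.

\begin{Cor}\label{cor:proper}
Let $q$ be extracted from $s$.
\begin{enumerate}
\item $q\leq p$.
\item\label{pr:cont} Let $r\leq q$ via the evolution $h$, and let $n\in\omega$.
Then $h$ can be continued on levels $\geq n$, one of which has height $\lambda$,
such that some $r'\leq r$ extends every condition that the new final row is below.
\item $q$ is $(M,Q)$-generic.
\end{enumerate}
In particular, $Q$ is proper.
\end{Cor}

\begin{proof}
(1) is Lemma~\ref{lem:extract}(\ref{ex:sim}) for $l=c=0$. For (2), make a late
step of $r$, use Lemma~\ref{lem:extract}(\ref{ex:below}) and raise the clocks. If
$\cD\in M$ is open dense in $Q$ and $n$ is large, then by (C3) the final row in
(2) is below a member of $\cD\cap M$. This gives (3).
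\end{proof}

\subsection{The chain condition}

The next lemma plays the role of the local $\Delta$-property of~\cite{KS}.

\begin{Def}
Conditions $p$ and $p'$, with domains $D$ and $D'$, are \emph{twins} if:
\begin{itemize}
\item They have the same skeleton, and $p'$ is the image of $p$ under an order
isomorphism $\pi:D\to D'$ (applied to the domains of all states reachable from
$p$).
\item $D\cup D'$ is partitioned into convex \emph{blocks}. Each block is either a
singleton fixed by $\pi$, or has the form $\pi[E]\cup E$, where $E\subseteq D$ and
$\pi[E]$ lies entirely below $E$.
\end{itemize}
\end{Def}

\begin{Lem}\label{lem:twins}
Twins are compatible.
\end{Lem}

\begin{proof}
Let $\bT$ be the common skeleton. Choose $j_0<j_1<\cdots$ with
$\nor(T_{j_n})\geq(n+1)^2$. The nodes of $T_n'$ are the chains
$\bar\nu=(\nu_0<\dots<\nu_n)$ in $T_{j_n}$, with $\bar\nu^+=\nu_0^+$ and
$\bar\nu^-=\nu_n^-$. A chain is below another one if all its nodes are below all
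nodes of the other. Then $\nor(T_n')>n$, and $R(\bar\nu)=\{\nu_0,\dots,\nu_n\}$
defines a refinement $\bT'\to\bT$. A word $w$ of $\bT'$ with all levels at least
$k$ has components $w^{(0)}<\dots<w^{(k)}$ in $R(w)$.

We use three kinds of states over $\bT'$: the lifts of the states reachable from
$p$, their images under $\pi$, and \emph{double states}. A double state is given
by a segment $\vec S=(S_0,\dots,S_k)$ of states reachable from $p$, whose domain
is the intersection of $D$ with a union of blocks, and by a clock $c\geq k$ such
that $j_c$ is at least the clock of each $S_i$. Its domain is this union of
blocks, and its value is $\val(S_0)$.

For such an $\vec S$ we define a segment $\vec S^\#$ over $\bT'$. Cut $\vec S$
between two consecutive states whenever no block meets both. If the domain of a
resulting part is the set $E$ of a single block $\pi[E]\cup E$, replace this part
by the $\pi$-images of its lifts, followed by its lifts. Turn every other part
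into a double state. All clocks are taken sufficiently large.

The transition of the double state of $\vec S$ by a word $w$ is
\[
  \bigl((S_0\cdot w^{(0)})\cat\cdots\cat(S_k\cdot w^{(k)})\bigr)^\#.
\]
(A1) and (A2) are clear. For (A3), let $\xi$ lie in the block $K$, and let $w$
start late. Before we apply $\#$, the following are leaders: $\min(K\cap D)$, the
least element of $\dom(\vec S)$ above $K$ (if there is one), and $\xi$ or
$\pi^{-1}(\xi)$, whichever lies in $K\cap D$. So $K\cap D$ is the domain of one of
the parts, and $\xi$ becomes a leader.

Relate each double state to its segment $\vec S$, each lift to its original, and
each $\pi$-image of a lift to the empty segment. This is an $R$-simulation, and
it shows $p^\#\leq p$. Symmetrically, $p^\#\leq p'$.
\end{proof}

\begin{Lem}\label{lem:cc}
Under CH, $Q$ is $\aleph_2$-cc.
\end{Lem}

\begin{proof}
Let $\cA$ be an antichain. Take $N\prec H(\theta)$ of size $\aleph_1$, closed
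under countable sequences, with $\cA,\lambda\in N$. Suppose that
$p\in\cA\setminus N$, and let $D=\dom(p)$. For $\rho\in D$, let $\rho^*$ be the
least ordinal $\geq\rho$ in $N$, and put $D^*=\{\rho^*:\rho\in D\}$.

The isomorphism type of $p$ belongs to $N$. So do $D\cap N$ and the sequence of
the $\rho^*$, indexed by the order type of $D$. By elementarity there is a copy
$p'=\pi(p)$ in $\cA\cap N$ such that $\pi$ fixes $D\cap N$, and such that for
$\rho\in D\setminus N$ the ordinal $\pi(\rho)$ is below $\rho^*$ and above all
elements of $D^*\cap\rho^*$.

For $\delta\in D^*$ let $E_\delta=\{\rho\in D\setminus N:\rho^*=\delta\}$. Then
$\pi[E_\delta]\subseteq N\cap\delta$ lies below $E_\delta$. So the nonempty sets
$\pi[E_\delta]\cup E_\delta$ and the singletons from $D\cap N$ are blocks, and
$p,p'$ are twins. Since $p\neq p'$, this contradicts Lemma~\ref{lem:twins}. Hence
$\cA\subseteq N$.
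\end{proof}

\section{Two simple P-points}

We now make the assumptions of the Main Theorem. Let $\lambda$ be the ordinal sum
$\mu+\kappa$, so $\lambda$ has size $\mu$ and cofinality $\kappa$. Each of the two
ultrafilters comes from one application of the extraction in
Section~\ref{ss:extract}.

Both applications start in the same way. Given $p\in Q$ and a name $\dot A$ for a
subset of $\omega$, take $M$ containing both. Let $x$ and $s$ be as in
Corollary~\ref{cor:proper}. For $t\in\Omega_\lambda$, put $\psi_k(t)=1$ if $t$ is
below a condition that forces $k\in\dot A$, and $\psi_k(t)=0$ otherwise. Let
\[
  A_t=\{k:\psi_k(t')=1\text{ for $x(t)$-almost all }t'\}.
\]
Almost every outcome is below a condition that decides ``$k\in\dot A$'', and no
row is below two incompatible conditions. So passing to the complement of
$\dot A$ replaces each $A_t$ by its complement.

Each application has its own coloring $\psi:\Omega_\lambda\to2$, with $\psi(t)=1$
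for $x(s)$-almost all $t$. We extract $q$ using the sets $A_t$ and the colorings
$\chi_k=(\psi,\psi_k)$. Let $q_1$ be the end of a late step of $q$, at level
$n_0$, say. Lemma~\ref{lem:extract}(\ref{ex:color}) gives the following for every
run that starts with this step:
\begin{gather}
  \psi(t_n)=1\text{ for all }n>n_0.\label{eq:psi}\\
  \parbox{0.8\textwidth}{If $k\in A_{t_n}$, $k\leq m_n$, and some level $\geq n$
  has height $\lambda$, then the final row is below a condition that forces
  $k\in\dot A$.}\label{eq:read}
\end{gather}

\subsection{The old P-points}

\begin{Lem}\label{lem:ppoint}
Every P-point $\cU$ of the ground model generates an ultrafilter in the
extension.
\end{Lem}

\begin{proof}
Let $\psi(t)=1$ iff $A_t\in\cU$. By passing to the complement of $\dot A$, we may
assume that this holds for almost all outcomes of $s$. We will find $q_2\leq q_1$
and $B'\in\cU$ such that $q_2$ forces $B'\subseteq\dot A$.

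There are only countably many rows. So some $B\in\cU$ is almost contained in each
$A_t$ that belongs to $\cU$. Starting with $n_0$, choose $n_0<n_1<\cdots$ such
that
\[
  B\setminus n_{i+1}\subseteq A_t
  \quad\text{for all }t\in\Sigma_{n_i+1}\text{ with }A_t\in\cU.
\]
Split the positive integers by parity into $I$ and $J$, in such a way that
$B'=B\cap\bigcup_{i\in I}[n_i,n_{i+1})$ belongs to $\cU$. Let $q_2$ be a lift of
$q_1$ to the skeleton $(U_{n_j})_{j\in J}$, along the inclusion.

Fix $k\in B'$, say $n_i\leq k<n_{i+1}$ with $i\in I$, and fix $r\leq q_2$. Then
$r\leq q$ via an evolution that starts with the step at $n_0$ and otherwise uses
only levels $n_j$ with $j\in J$. So the levels below $k$ that it uses are at most
$n_{i-1}$, and its run satisfies $t_k\in\Sigma_{n_{i-1}+1}$. By~\eqref{eq:psi} we
have $A_{t_k}\in\cU$, and so $k\in A_{t_k}$. Now apply
Corollary~\ref{cor:proper}(\ref{pr:cont}) with $n=k$. By~\eqref{eq:read}, some
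extension of $r$ forces $k\in\dot A$.
\end{proof}

Since $Q$ is proper, the generated ultrafilter is again a P-point.

\subsection{The generic tower}

\begin{Lem}\label{lem:ultra}
$Q$ forces that for every $A\subseteq\omega$ there is a $\delta<\lambda$ such that
$a_\delta$ is contained in or disjoint from $A$.
\end{Lem}

\begin{proof}
Let $\psi(t)=1$ iff $t$ is positive. Each $\dot x(t)$ is an ultrafilter. So by
passing to the complement of $\dot A$, we may assume that almost all outcomes of
$s$ are positive. Choose $\delta<\lambda$ above $M\cap\lambda$, and put
$q_2=q_1\cat[\delta]$. We show that $q_2$ forces $a_\delta\subseteq\dot A$.

Let $r\leq q_2$, via the evolution $h$, have a state with leader $\delta$ whose
value contains $z$. It is enough to find an extension of $r$ that forces
$z\in\dot A$. By~\ref{facts:ev} there is a level $n>n_0$ with
$z\in h_\delta(n)^+$, and $h_\rho(n)<h_\delta(n)$ for all $\rho\in\dom(q)$.

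The step at $n_0$, followed by the restriction of $h$ to $\dom(q)$, is an
evolution that witnesses $r\leq q$. In its run, level $n$ has height $\lambda$ and
uses only nodes strictly below $h_\delta(n)$. By~\eqref{eq:psi}, $t_n$ is
positive. So $z\in A_{t_{n+1}}$ by (C4). Also $z\leq m_{n+1}$. Now
Corollary~\ref{cor:proper}(\ref{pr:cont}) and~\eqref{eq:read} give the required
extension.
\end{proof}

\subsection{Proof of the main theorem}

By Corollary~\ref{cor:proper} and Lemma~\ref{lem:cc}, $Q$ is proper and
$\aleph_2$-cc. So it preserves all cardinals and cofinalities.

By CH, the ground model has a simple $P_{\aleph_1}$-point. By
Lemma~\ref{lem:ppoint}, its generating tower still generates an ultrafilter in the
extension. So there is a simple $P_{\aleph_1}$-point, and $\mathfrak u=\aleph_1$.

Fix a cofinal $\Lambda\subseteq\lambda$ of order type $\kappa$. By
Lemmas~\ref{lem:tower} and~\ref{lem:ultra}, $(a_\delta)_{\delta\in\Lambda}$
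generates a simple $P_\kappa$-point. So $\kappa\leq\mathfrak s$. Since
$\mathfrak s\leq\mathfrak d$ holds in ZFC, the following two lemmas complete the
proof.

\begin{Lem}
$Q$ forces $\mathfrak d\leq\kappa$.
\end{Lem}

\begin{proof}
Let $p\in Q$, and let $\dot g$ be a name for an element of $\omega^\omega$. Take
$M$ containing both, and extract $q\leq p$. By (C3), for each $k$ there is an
$f(k)$ such that every successor of height $\lambda$ at a level $n\geq f(k)$ is
below a condition that decides $\dot g(k)$. Let $F(k,n)$ bound the finitely many
values that occur in this way.

Choose $\delta\in\Lambda$ above $M\cap\lambda$. As in the proof of
Lemma~\ref{lem:ultra}, the index $\delta$ can only move at levels of height
$\lambda$. So, by Corollary~\ref{cor:proper}(\ref{pr:cont}), $q\cat[\delta]$
forces $\dot g(k)\leq F(k,n)$, where $n\geq f(k)$ is least such that $a_\delta$
meets a set of $U_n$. This bound is defined from $a_\delta$ and from
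$(f,F,\bU)$, which is coded by a ground model real. By CH there are at most
$\aleph_1\cdot\kappa=\kappa$ such bounds.
\end{proof}

\begin{Lem}
$Q$ forces $2^{\aleph_0}=\mu$.
\end{Lem}

\begin{proof}
By Lemma~\ref{lem:tower} there are $\mu$ different sets $a_\rho$. Conversely,
$|Q|\leq\mu^{\aleph_0}=\mu$. By properness, every real in the extension has a name
that mentions only countably many conditions, and there are at most $\mu$ such
names.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS87}
A.~Blass and S.~Shelah.
There may be simple $P_{\aleph_1}$- and $P_{\aleph_2}$-points and the
Rudin--Keisler ordering may be downward directed.
\emph{Ann. Pure Appl. Logic}, 33:213--243, 1987.

\bibitem{BS89}
A.~Blass and S.~Shelah.
Ultrafilters with small generating sets.
\emph{Israel J. Math.}, 65:259--271, 1989.

\bibitem{BM}
C.~Br\"auninger and H.~Mildenberger.
A simple $P_{\aleph_1}$-point and a simple $P_{\aleph_2}$-point.
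\emph{J. Eur. Math. Soc.}, 25, 2023.

\bibitem{BF}
J.~Brendle and V.~Fischer.
Mad families, splitting families and large continuum.
\emph{J. Symbolic Logic}, 76:198--208, 2011.

\bibitem{CKM}
M.~A. Cardona, L.~D. Klausner, and D.~A. Mej\'{\i}a.
Continuum many different things: localisation, anti-localisation and Yorioka
ideals. arXiv:2110.11614.

\bibitem{FGKS}
A.~Fischer, M.~Goldstern, J.~Kellner, and S.~Shelah.
Creature forcing and five cardinal characteristics in Cicho\'n's diagram.
\emph{Arch. Math. Logic}, 56:1045--1103, 2017.

\bibitem{Go}
W.~T. Gowers.
Lipschitz functions on classical spaces.
\emph{European J. Combin.}, 13:141--151, 1992.

\bibitem{GK}
O.~Guzm\'an and D.~Kalajdzievski.
The ultrafilter and almost disjointness numbers.
\emph{Adv. Math.}, 386:107805, 2021.

\bibitem{HS}
N.~Hindman and D.~Strauss.
\emph{Algebra in the Stone--\v{C}ech compactification}.
De Gruyter, Berlin, second edition, 2012.

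\bibitem{KS}
J.~Kellner and S.~Shelah.
Creature forcing and large continuum: the joy of halving.
\emph{Arch. Math. Logic}, 51:49--70, 2012.

\bibitem{Lu}
M.~Lupini.
Gowers' Ramsey theorem for generalized tetris operations.
\emph{J. Combin. Theory Ser. A}, 149:101--114, 2017.

\bibitem{Ny}
P.~Nyikos.
Special ultrafilters and cofinal subsets of $({}^\omega\omega,<^*)$.
\emph{Arch. Math. Logic}, 59:1009--1026, 2020.

\bibitem{Sh}
S.~Shelah.
\emph{Proper and improper forcing}.
Springer, Berlin, second edition, 1998.

\end{thebibliography}

\end{document}
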